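\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}

\DeclareMathOperator\tr{tr}
\newcommand*\id{\mathrm{id}}
\newcommand*\ZZ{\mathbb{Z}}
\newcommand*\QQ{\mathbb{Q}}
\newcommand*\RR{\mathbb{R}}
\newcommand*\CC{\mathbb{C}}
\newcommand*\FF{\mathbb{F}}
\newcommand*\OK{\mathcal{O}_K}
\newcommand*\An{\mathbf{A}_n}
\newcommand*\scal[2]{\langle #1\mid #2\rangle}

\begin{document}

\title{Perfect families and the least dense extreme lattice%
  \footnote{MSC 2020: 11H55 (11H31, 05B35).
  Keywords: perfect lattice; extreme form; Hermite function; Humbert form;
  Cayley's formula.}}
\author{Claude}
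\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conjecture attributed to Coxeter (1951) predicts that the root lattice $\An$
is the least dense extreme lattice of dimension~$n$. We prove it in every
dimension, in the stronger form which covers all perfect lattices, and we show
that $\An$ is the only minimizer up to similarity.

We treat perfection as a property of an arbitrary finite family
of vectors. It then passes to quotient spaces, and an induction shows that a
perfect family in $\RR^n$ contains at least $(n+1)^{n-1}$ bases, as many as
there are trees on $n+1$ labelled vertices.

The same count gives a lower bound for the Hermite function of extreme Humbert
forms over any number field. This bound is asymptotically sharp over the Gaussian
and the Eisenstein integers.
\end{abstract}

Let $\Lambda$ be a lattice in a Euclidean space of dimension~$n$. Write
$\min\Lambda$ for the least squared length of its nonzero vectors and
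$\det\Lambda$ for the determinant of a Gram matrix. The density of the ball
packing attached to $\Lambda$ is measured by the \emph{Hermite function}
\begin{equation*}
  \gamma(\Lambda)=\frac{\min\Lambda}{(\det\Lambda)^{1/n}},
\end{equation*}
and the lattices at which $\gamma$ has a local maximum are called \emph{extreme}.
Much work has gone into estimating the highest of these local maxima
(see \cite{Klartag} for recent progress). Our subject is the lowest one.

Korkine and Zolotareff (1877) \cite{KZ} showed that an extreme lattice is
\emph{perfect}: no nonzero quadratic form vanishes on all its minimal vectors.
Voronoi (1908) \cite{Voronoi} completed this into a characterization of
extremality. The root lattice $\An$ is extreme in every dimension, with
$\gamma(\An)=2(n+1)^{-1/n}$. A conjecture usually attributed to Coxeter (1951)
\cite{Coxeter} asserts that no extreme lattice of dimension $n$ is less dense than
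$\An$. Its stronger form asserts the same for perfect lattices. We refer to
\cite{Martinet} for background.

In small dimensions the conjecture reduces to a finite check, since perfect
lattices have been enumerated for $n\le5$ (Korkine, Zolotareff, 1877 \cite{KZ}),
$n=6$ (Barnes, 1957 \cite{Barnes}), $n=7$ (Jaquet-Chiffelle, 1993 \cite{Jaquet}),
$n=8$ (Dutour Sikiri\'c, Sch\"urmann, Vallentin, 2007 \cite{DSV}) and $n=9$
(Dutour Sikiri\'c, van Woerden, 2025 \cite{DW}). In arbitrary dimension,
Hadamard's inequality gives $\gamma(\Lambda)\ge1$ for every perfect lattice.
It is also known that $\An$ is the only perfect lattice in which any $n$
independent minimal vectors form a basis (\cite{KZ}; see \cite[Chap.~6]{Martinet},
and compare \cite{Heller}). To our knowledge, the general case has remained open.

\medskip

We prove the conjecture in its stronger form:
\emph{every perfect lattice of dimension $n$ satisfies}
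\begin{equation*}
  \gamma(\Lambda)\ge 2(n+1)^{-1/n},
\end{equation*}
\emph{with equality only if it is similar to $\An$.}

A related setting is the theory of Voronoi spaces of Pache (2008) \cite{Pache}.
There, perfection and the design property belong to an arbitrary finite set of
vectors, relative to a space of selfadjoint operators, and one Voronoi
characterization links them to extremality in many spaces of forms at once.
Our induction also works with arbitrary finite families. The projection of a set of minimal
vectors is in general not a set of minimal vectors. But the projection of a
perfect family is still perfect, and it moreover contains several disjoint bases
that are not needed for its perfection. Keeping track of these spare bases leads
to a sharp count. The paper is divided as follows:

\begin{itemize}
  \item Section~\ref{sectFamilies} introduces perfect families, recalls their
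    relation to extremality, and describes the examples which show that our
    bounds are sharp;
  \item Section~\ref{sectCount} bounds from below the number of bases in a
    perfect family (Theorem~\ref{thmCount}) and examines the case of equality;
  \item Section~\ref{sectCoxeter} turns this count into a bound for the
    determinant of a lattice (Theorem~\ref{thmDet}), from which Coxeter's
    conjecture follows (Corollary~\ref{corCoxeter});
  \item Section~\ref{sectHumbert} treats Humbert forms over a number field
    (Theorem~\ref{thmHumbert}).
\end{itemize}

Several ingredients are borrowed. Perfection of general families of vectors is
also studied by Bavard \cite{Bavard} and Martinet \cite{Martinet}. The recursion
in Section~\ref{sectCount} is modelled on a classical proof of Cayley's formula
\cite{Cayley} by counting rooted forests (see \cite{AZ}). The use of the
Cauchy--Binet formula in Lemma~\ref{lemBinet} is familiar from the study of
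contact points of convex bodies (see, e.g., \cite{PS}). The new step is the
observation that Cayley's number is a lower bound for \emph{every} perfect family.

\section{Perfect families}\label{sectFamilies}

This section fixes the language. We work with real and complex vector spaces
simultaneously. A reader interested only in Coxeter's conjecture may take
$\FF=\RR$, $b=1$ and $K=\QQ$ throughout.

\subsection{Conventions}

Let $\FF$ be $\RR$ or $\CC$, and let $b=\dim_\RR\FF$. Let $V$ be an $\FF$-vector
space of dimension $n\ge0$. A \emph{form} on $V$ is a quadratic form if
$\FF=\RR$, and a Hermitian form if $\FF=\CC$. In both cases we regard it as a
function $V\to\RR$. The forms make up a real vector space of dimension
\begin{equation*}
  D(n)=n+b\,\frac{n(n-1)}2.
\end{equation*}

A \emph{family} in $V$ is a collection $X=(x_i)_{i\in I}$ of vectors indexed by a
finite set; repetitions and zero vectors are allowed. For $J\subseteq I$, we
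write $X_J$ for the corresponding subfamily. For a subspace $U$ of $V$, we write
$X/U$ for the image of $X$ in $V/U$, which is still indexed by~$I$. Finally, we set
\begin{equation*}
  \beta(X)=\bigl|\{J\subseteq I\mid X_J\ \text{is a basis of}\ V\}\bigr|.
\end{equation*}
If $n=0$, the only basis is the empty one, and $\beta(X)=1$.

\subsection{Perfection and designs}

\begin{Definition}
  A family $X=(x_i)_{i\in I}$ is \emph{perfect} when the zero form is the only
  form that vanishes at every $x_i$. It is \emph{exactly perfect} when, in
  addition, $|I|=D(n)$.
\end{Definition}

This is perfection in the sense of \cite{Pache} for the special linear group
of~$V$. It says that the evaluations $H\mapsto H(x_i)$ span the dual of the space
of forms. Hence every perfect family has an exactly perfect subfamily, and the
members of an exactly perfect family are nonzero and pairwise nonproportional.
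A perfect family spans $V$: otherwise $|z|^2$ would vanish on it for some nonzero
linear form~$z$.

For a family in $\FF^n$, equipped with its standard scalar product, we put
\begin{equation*}
  M(X)=\sum_{i\in I}x_ix_i^*.
\end{equation*}
A family of nonzero vectors of equal length is a \emph{$2$-design}, or is
\emph{strongly eutactic}, when $M(X)$ is a scalar matrix.

\begin{Lemma}\label{lemBinet}
  For every family $X$ in $\FF^n$, with $n\ge1$, we have
  \begin{equation*}
    \sum_{J\subseteq I,\ |J|=n}|\det X_J|^2
    \le\Bigl(\frac1n\sum_{i\in I}\scal{x_i}{x_i}\Bigr)^n,
  \end{equation*}
  with equality if and only if $M(X)$ is scalar.
\end{Lemma}

\begin{proof}
  By the Cauchy--Binet formula, the left-hand side is $\det M(X)$. The right-hand
  side is $(\tr M(X)/n)^n$. The claim is therefore the inequality between the
  geometric and arithmetic means of the eigenvalues of $M(X)$.
\end{proof}

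\subsection{Humbert forms and extremality}

Let $K$ be a number field of degree $d$, with ring of integers $\OK$, and let
$n\ge1$. The letters $\sigma$ and $\tau$ denote embeddings of $K$ into~$\CC$.

\begin{Definition}
  A \emph{Humbert form} of rank $n$ over $K$ is a $d$-tuple $A=(A_\sigma)_\sigma$
  of positive definite Hermitian $n\times n$ matrices such that
  $A_{\bar\sigma}=\overline{A_\sigma}$. We write $A_\sigma(y)=y^*A_\sigma y$ and
  \begin{gather*}
    A[x]=\prod_\sigma A_\sigma(\sigma x),\qquad
    \det A=\prod_\sigma\det A_\sigma,\\
    \mu(A)=\min_{x\in\OK^n\setminus\{0\}}A[x],\qquad
    \gamma(A)=\frac{\mu(A)}{(\det A)^{1/n}}.
  \end{gather*}
  The vectors at which the minimum is attained are the \emph{minimal vectors}
  of~$A$. The form $A$ is \emph{extreme} when it is a local maximum of~$\gamma$.
\end{Definition}

For $K=\QQ$ we recover the Hermite function of lattices. For $K$ imaginary
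quadratic, $A$ amounts to a single Hermitian form $A_\tau$, and $\gamma(A)$ is the
square of its minimum divided by $(\det A_\tau)^{2/n}$.

The minimum $\mu(A)$ exists because only finitely many values $A[x]$ lie below any
given bound (compare \cite{Icaza}). Indeed, by Dirichlet's unit theorem there is a
constant $\kappa$ such that every nonzero $x\in\OK^n$ has a multiple $ux$, with $u$
a unit, satisfying $A_\sigma(\sigma(ux))\le\kappa A[x]^{1/d}$ for all~$\sigma$.
We have $A[ux]=A[x]$, and these inequalities confine $ux$ to a finite set once
$A[x]$ is bounded.

The next proposition is the part of the Voronoi characterization that we need.
It is known \cite{KZ,Voronoi,Coulangeon,Pache}, and we recall the short proof.

\begin{Proposition}\label{propVoronoi}
  Let $A$ be a Humbert form and $\tau$ an embedding of $K$. Let $\FF=\RR$ if
  $\tau$ is real, and $\FF=\CC$ otherwise.
  \begin{enumerate}[(i)]
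    \item If $A$ is extreme, there is a family $X$ of minimal vectors such that
      $\tau X$ is exactly perfect in $\FF^n$.
    \item Suppose that $K$ is $\QQ$ or imaginary quadratic. If there is a family
      $X$ of minimal vectors such that $\tau X$ is perfect and is a $2$-design
      for the scalar product $A_\tau$, then $A$ is extreme.
  \end{enumerate}
\end{Proposition}

\begin{proof}
  (i) If there is no such family, some nonzero form $H$ vanishes at $\tau x$ for
  every minimal vector~$x$. Let $A^t$ be obtained by replacing $A_\tau$ with
  $A_\tau+tH$, and $A_{\bar\tau}$ with its conjugate. We have $A^t[x]=\mu(A)$ for
  all minimal vectors $x$ of $A$. The other values $A[x]$, $x\ne0$, are bounded
  below by a number larger than $\mu(A)$, and $A^t[x]/A[x]$ tends to $1$
  uniformly in $x$ as $t\to0$. So $\mu(A^t)=\mu(A)$ for small $|t|$. On the other
  hand, $t\mapsto\log\det(A_\tau+tH)$ is strictly concave. Hence, for every small
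  $t\ne0$, one of $\gamma(A^t)$ and $\gamma(A^{-t})$ exceeds $\gamma(A)$.

  (ii) Take orthonormal coordinates for $A_\tau$. Up to scaling, the forms near
  $A_\tau$ are the $\id+H$ with $H$ small and $\tr H=0$. If $H\ne0$, the values of
  $H$ on $\tau X$ have sum zero by the design property, and they are not all zero
  by perfection. By compactness, the least of them is at most $-c\|H\|$, for some
  $c>0$ independent of $H$. Since $\det(\id+H)=1+O(\|H\|^2)$, the Hermite function
  decreases for small $H\neq0$.
\end{proof}

\subsection{Examples}\label{parExamples}

\begin{enumerate}[1.]
  \item\label{exAn} \textit{The root lattice $\An$.}
    It consists of the vectors of $\ZZ^{n+1}=\ZZ e_0\oplus\dots\oplus\ZZ e_n$ whose
    coordinates have sum zero. Its minimum is $2$ and its determinant is $n+1$.
    Let $X$ be the family of the $e_i-e_j$ with $i>j$. In terms of the basis
    $u_i=e_i-e_0$, it consists of the $u_i$ and the $u_i-u_j$, so it is exactly
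    perfect. We have $M(X)=(n+1)\id$ on the span of the lattice, so $\An$ is
    extreme.

    The bases in $X$ correspond to the spanning trees of the complete graph on
    $n+1$ vertices, and $\beta(X)=(n+1)^{n-1}$ by Cayley's formula. If we append
    $k$ further copies of $(u_1,\dots,u_n)$, the matrix-tree theorem shows that
    the number of bases becomes $(k+1)(n+k+1)^{n-1}$.

  \item\label{exComplex} \textit{Gaussian and Eisenstein lattices.}
    Let $\epsilon$ be a primitive root of unity of order $m=4$ or $m=3$, let
    $K=\QQ(\epsilon)$, and let $n\ge3$. Consider
    \begin{equation*}
      \Lambda=\{x\in\OK^n\mid x_1+\dots+x_n\in(1-\epsilon)\OK\}.
    \end{equation*}
    This module has the basis $(1-\epsilon)e_1$, $e_2-e_1$, \dots, $e_n-e_1$.
    The standard Hermitian form has determinant $|1-\epsilon|^2$ in this basis.
    Its minimum on $\Lambda$ is $2$, and is attained at the vectors
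    $e_j-\epsilon^le_k$ with $j<k$ and $0\le l<m$.

    These vectors form a $2$-design, because $\sum_l\epsilon^l=0$. Suppose that a
    form $H$ vanishes on them. Summing over $l$ gives $H_{jj}+H_{kk}=0$ for all
    $j\ne k$, so the diagonal of $H$ is zero, as $n\ge3$. Then
    $\Re(\epsilon^lH_{jk})=0$ for all $l$, so $H=0$. By
    Proposition~\ref{propVoronoi}, we obtain an extreme Humbert form of rank $n$
    over $K$, with $\gamma=4\,|1-\epsilon|^{-4/n}$.
\end{enumerate}

\section{Number of bases in a perfect family}\label{sectCount}

This section is pure linear algebra: it involves neither a lattice nor a scalar
product. We first describe the quotients of a perfect family, then count its
bases, and finally extract from the case of equality the information needed in
Section~\ref{sectCoxeter}.

\subsection{Quotients}

\begin{Definition}
  Let $k\ge0$. A family $X=(x_i)_{i\in I}$ in $V$ \emph{has $k$ spare bases} when
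  there are pairwise disjoint subsets $I_0,I_1,\dots,I_k$ of $I$ such that
  $X_{I_0}$ is exactly perfect and each of $X_{I_1},\dots,X_{I_k}$ is a basis
  of~$V$.
\end{Definition}

Thus a family has $0$ spare bases if and only if it is perfect. When $V=\{0\}$,
every family has $k$ spare bases for all $k$, the sets $I_j$ being empty.

\begin{Lemma}\label{lemQuotient}
  If $X$ has $k$ spare bases and $U$ is a subspace of $V$ of dimension~$t$, then
  $X/U$ has $k+bt$ spare bases.
\end{Lemma}

\begin{proof}
  The image of a basis of $V$ contains a basis of $V/U$. It is therefore enough to
  treat the case $k=0$, and we may assume that $m=n-t$ is positive.

  Choose linear coordinates $y_1,\dots,y_m,z_1,\dots,z_t$ on $V$ such that $U$ is
  defined by $y_1=\dots=y_m=0$. Consider the following monomials, arranged in
  $1+bt$ blocks:
  \begin{itemize}
    \item a first block of $D(m)$ monomials, namely the $y_py_q$ with $p\le q$ if
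      $\FF=\RR$, and all the $y_p\bar y_q$ if $\FF=\CC$;
    \item for each $j$, the block $(\bar z_jy_1,\dots,\bar z_jy_m)$;
    \item if $\FF=\CC$, for each $j$, also the block
      $(z_j\bar y_1,\dots,z_j\bar y_m)$.
  \end{itemize}
  These monomials are linearly independent over $\FF$ as functions on~$V$. The real
  and imaginary parts of any linear combination of them are forms. Since $X$ is
  perfect, the monomials remain linearly independent when restricted to~$X$.

  So the matrix of their values, with one row for each $i\in I$ and one column for
  each monomial, has full column rank. Keep a set of rows giving an invertible
  square matrix, and expand its determinant along the blocks of columns by
  Laplace's rule. The result is a signed sum, over the partitions of the rows into
  sets of the same sizes as the blocks, of products of one minor from each block.
  At least one product is nonzero. We thus obtain disjoint subsets
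  $I_0,I_1,\dots,I_{bt}$ of $I$, one for each block, on which the corresponding
  minors are all nonzero.

  For the first block, this says that $X_{I_0}/U$ is exactly perfect. For another
  block, with set of rows $I_l$, the minor is, up to complex conjugation,
  \begin{equation*}
    \prod_{i\in I_l}\overline{z_j(x_i)}\ \cdot\
    \det\bigl(y_p(x_i)\bigr)_{i\in I_l,\ 1\le p\le m}.
  \end{equation*}
  As it is nonzero, $X_{I_l}/U$ is a basis of $V/U$.
\end{proof}

\subsection{The lower bound}

For integers $n,k\ge0$, we set
\begin{equation*}
  g(n,k)=(k+1)(bn+k+1)^{n-1}.
\end{equation*}
Note that $g(0,k)=1$.

\begin{Theorem}\label{thmCount}
  If a family $X$ in a space of dimension $n$ has $k$ spare bases, then
  $\beta(X)\ge g(n,k)$. In particular, a perfect family contains at least
  $(n+1)^{n-1}$ bases if $\FF=\RR$, and at least $(2n+1)^{n-1}$ bases if $\FF=\CC$.
\end{Theorem}

For $\FF=\RR$, Example~\ref{exAn} of Paragraph~\ref{parExamples} shows that the
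bound is attained for all $n$ and $k$. The proof rests on two ways of sorting
bases.

\begin{Lemma}\label{lemSorting}
  Let $X=(x_i)_{i\in I}$ be a family in a space $V$ of dimension $n\ge1$.
  \begin{enumerate}[(i)]
    \item We have
      \begin{equation*}
        n\,\beta(X)=\sum_{i\in I,\ x_i\ne0}\beta(X/\FF x_i).
      \end{equation*}
    \item Let $R\subseteq I$ be such that $X_R$ is a basis of $V$. For
      $T\subseteq R$, let $U_T$ be the span of $X_T$. Then
      \begin{equation*}
        \beta(X)=\sum_{T\subseteq R}\beta(X_{I\setminus R}/U_T).
      \end{equation*}
  \end{enumerate}
\end{Lemma}

\begin{proof}
  If $X_T$ is linearly independent and $J$ is disjoint from $T$, then
  $X_{T\cup J}$ is a basis of $V$ if and only if $X_J$ maps to a basis of the
  quotient by the span of $X_T$. Hence the term of index $i$ in (i) counts the
  bases whose index set contains $i$, and each basis is counted $n$ times.
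  Likewise, the term of index $T$ in (ii) counts the bases whose index set meets
  $R$ exactly in~$T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCount}]
  We use induction on $n$ and, for fixed $n$, induction on $k$. The case $n=0$ is
  trivial, so let $n\ge1$.

  (a) Suppose that $k=0$. The family has at least $D(n)$ nonzero members $x_i$.
  For each of them, $X/\FF x_i$ has $b$ spare bases by Lemma~\ref{lemQuotient}.
  Lemma~\ref{lemSorting}(i) and the induction hypothesis give
  \begin{equation}\label{eqFirst}
    \beta(X)\ge\frac{D(n)}n\,g(n-1,b)=\frac{(b+1)D(n)}n\,(bn+1)^{n-2}.
  \end{equation}
  The factor $(b+1)D(n)/n$ equals $n+1$ if $b=1$, and $3n$ if $b=2$. In both cases
  it is at least $bn+1$. So $\beta(X)\ge g(n,0)$.

  (b) Suppose that $k\ge1$, and let $R=I_k$ be the index set of the last spare
  basis. The family $X_{I\setminus R}$ has $k-1$ spare bases. Let $T\subseteq R$
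  have $t$ elements. By Lemma~\ref{lemQuotient}, the family
  $X_{I\setminus R}/U_T$ has $k-1+bt$ spare bases, in a space of dimension $n-t$.
  The induction hypothesis applies to it, because either the dimension has dropped,
  or $t=0$ and the number of spare bases has dropped. With $s=bn+k$, we get
  \begin{equation}\label{eqSecond}
    \beta(X_{I\setminus R}/U_T)\ge g(n-t,\,k-1+bt)=(k+bt)\,s^{n-t-1}.
  \end{equation}
  We sum over $T$, using Lemma~\ref{lemSorting}(ii) and the binomial theorem:
  \begin{align*}
    \beta(X)&\ge\sum_{t=0}^n\binom nt(k+bt)\,s^{n-t-1}
      =\frac{k(s+1)^n+bn(s+1)^{n-1}}{s}\\
      &=\frac{ks+k+bn}{s}\,(s+1)^{n-1}=(k+1)(s+1)^{n-1}=g(n,k).\qedhere
  \end{align*}
\end{proof}

\subsection{The case of equality}

\begin{Proposition}\label{propPlanes}
  Let $\FF=\RR$ and $n\ge2$. Let $X$ be an exactly perfect family with
  $\beta(X)=(n+1)^{n-1}$. Then every member $x_i$ of $X$ lies in $n-1$ distinct
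  two-dimensional subspaces, each of which contains two other members of~$X$.
\end{Proposition}

\begin{proof}
  For $b=1$, the right-hand side of \eqref{eqFirst} equals $(n+1)^{n-1}$. So there
  is equality in each term of the sum from which \eqref{eqFirst} was derived, and
  the family $Y=X/\RR x_i$ satisfies $\beta(Y)=g(n-1,1)$. Denote its members
  by~$y_j$. By Lemma~\ref{lemQuotient}, there are disjoint sets $I_0,R\subseteq I$
  such that $Y_{I_0}$ is exactly perfect and $Y_R$ is a basis. Neither set
  contains $i$, since $y_i=0$.

  Apply part (b) of the preceding proof to $Y$ and $R$. The bounds
  \eqref{eqSecond} add up to exactly $g(n-1,1)$, so each of them is an equality.
  In particular, for $r\in R$, the family $Z=Y_{I\setminus R}/\RR y_r$ satisfies
  \begin{equation*}
    \beta(Z)=g(n-2,1).
  \end{equation*}
  By Lemma~\ref{lemQuotient} applied to $Y_{I_0}$, there is a subset $J$ of $I_0$
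  such that $Z_J$ has one spare basis and
  \begin{equation*}
    |J|=D(n-2)+(n-2)=D(n-1)-1=|I_0|-1.
  \end{equation*}
  Theorem~\ref{thmCount} gives $\beta(Z_J)\ge g(n-2,1)$. Hence every basis in $Z$
  has its index set contained in~$J$.

  Let $j$ be the element of $I_0\setminus J$. If the member of $Z$ of index $j$
  were nonzero, it could be completed to a basis by members of the spanning family
  $Z_J$, which is impossible. So it is zero. This means that $x_j$ lies in the
  plane spanned by $x_i$ and $x_r$, and the indices $i$, $r$, $j$ are distinct.
  As $r$ runs through $R$ we obtain $n-1$ planes, which are distinct because $Y_R$
  is linearly independent.
\end{proof}

\section{The least dense perfect lattice}\label{sectCoxeter}

We return to lattices. Every basis of the ambient space made of vectors of
$\Lambda$ contributes at least $\det\Lambda$ to the sum in Lemma~\ref{lemBinet},
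so a lower bound for the number of bases is an upper bound for the determinant.
The vectors involved need not be minimal, and we state the result accordingly.

\subsection{Bound for the determinant}

\begin{Theorem}\label{thmDet}
  Let $\Lambda$ be a lattice in $\RR^n$, with $n\ge1$, and let $r>0$. Suppose that
  the vectors $x\in\Lambda$ with $\scal xx\le r$ form a perfect family. Then
  \begin{equation*}
    \det\Lambda\le(n+1)\Bigl(\frac r2\Bigr)^n,
  \end{equation*}
  with equality if and only if $\Lambda$ is isometric to $\sqrt{r/2}\,\An$.
\end{Theorem}

\begin{proof}
  After rescaling, we may assume that $r=2$. Let $X$ be an exactly perfect family
  of vectors of $\Lambda$ of squared length at most~$2$. It has $n(n+1)/2$ members.
  If $X_J$ is a basis of $\RR^n$, then $|\det X_J|^2$ is the product of
  $\det\Lambda$ and the square of the index in $\Lambda$ of the lattice generated
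  by $X_J$. By Theorem~\ref{thmCount} and Lemma~\ref{lemBinet},
  \begin{align*}
    (n+1)^{n-1}\det\Lambda
      &\le\beta(X)\det\Lambda
       \le\sum_{|J|=n}|\det X_J|^2\\
      &\le\Bigl(\frac1n\sum_{i\in I}\scal{x_i}{x_i}\Bigr)^n
       \le(n+1)^n.
  \end{align*}
  Hence $\det\Lambda\le n+1$, and $\An$ attains this bound.

  Suppose now that $\det\Lambda=n+1$. The case $n=1$ is clear, so let $n\ge2$.
  The four inequalities above are then equalities, which gives:
  \begin{enumerate}[(a)]
    \item $\beta(X)=(n+1)^{n-1}$;
    \item every basis of $\RR^n$ contained in $X$ is a $\ZZ$-basis of $\Lambda$;
    \item all members of $X$ have squared length $2$, and $X$ is a $2$-design,
      with $M(X)=(n+1)\id$.
  \end{enumerate}

  Let $x$ be a member of $X$. By (a) and Proposition~\ref{propPlanes}, it lies in
  $n-1$ distinct planes, each containing two other members $y$ and $y'$. Consider
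  one such plane. The vectors $x$, $y$, $y'$ are pairwise nonproportional, so
  $y'=\alpha x+\alpha'y$ with $\alpha\alpha'\ne0$. Complete $(x,y)$ to a basis
  contained in~$X$. Replacing $x$, respectively $y$, with $y'$ gives another such
  basis, whose determinant is multiplied by $\alpha$, respectively $\alpha'$.
  By (b), we have $|\alpha|=|\alpha'|=1$. As the three vectors have squared length
  $2$, it follows that $\scal xy=\pm1$, and in the same way $\scal x{y'}=\pm1$.

  Two of these planes meet only in the line $\RR x$, which contains no other member
  of~$X$. We have thus found $2(n-1)$ distinct members whose scalar product with
  $x$ is $\pm1$. On the other hand, the design property (c) gives
  \begin{equation*}
    \sum_{i\in I}\scal x{x_i}^2=\scal x{M(X)x}=2(n+1)=\scal xx^2+2(n-1).
  \end{equation*}
  So all the remaining members of $X$ are orthogonal to~$x$.

  Consequently, all scalar products between members of $X$ are integers. By (b),
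  $X$ generates $\Lambda$. Hence $\Lambda$ is a root lattice, that is, an even
  lattice generated by vectors of squared length~$2$.

  This lattice is irreducible. Indeed, if it were the orthogonal sum of two nonzero
  lattices, each member of $X$ would lie in one of the summands. The product of two
  nonzero linear forms, each vanishing on one summand, would then vanish on $X$,
  against perfection.

  By Witt's classification \cite[Chap.~4]{CS}, the irreducible root lattices are
  $\An$, $\mathbf{D}_n$ $(n\ge4)$, $\mathbf{E}_6$, $\mathbf{E}_7$ and
  $\mathbf{E}_8$, with respective determinants $n+1$, $4$, $3$, $2$ and $1$.
  Since $\det\Lambda=n+1$, the lattice is isometric to $\An$.
\end{proof}

\subsection{Consequences}

\begin{Corollary}[Coxeter's conjecture]\label{corCoxeter}
  Every perfect lattice $\Lambda$ of dimension $n$, and in particular every
  extreme one, satisfies
  \begin{equation*}
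    \gamma(\Lambda)\ge\gamma(\An)=2(n+1)^{-1/n}.
  \end{equation*}
  Equality holds if and only if $\Lambda$ is similar to $\An$.
\end{Corollary}

\begin{proof}
  Apply Theorem~\ref{thmDet} with $r=\min\Lambda$. Extreme lattices are perfect by
  Proposition~\ref{propVoronoi}(i).
\end{proof}

Since $\An$ is itself extreme, the lowest local maximum of the Hermite function is
now known in every dimension. Read in the other direction, Theorem~\ref{thmDet}
gives the exact volume below which the integer points of a centred ellipsoid must
lie on a quadric cone.

\begin{Corollary}
  Let $Q$ be a positive definite quadratic form on $\RR^n$ with
  $\det Q>(n+1)2^{-n}$. Then some nonzero quadratic form with integer coefficients
  vanishes at every $x\in\ZZ^n$ such that $Q(x)\le1$. The constant $(n+1)2^{-n}$
  cannot be lowered.
\end{Corollary}

\begin{proof}
  By Theorem~\ref{thmDet} with $r=1$, these points do not form a perfect family.
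  The conditions for a quadratic form to vanish on them are linear equations with
  integer coefficients, so they have a nonzero integer solution. The lattice
  $\An/\sqrt2$ shows that the constant is optimal.
\end{proof}

\section{Extreme Humbert forms}\label{sectHumbert}

Humbert forms provide another of the Voronoi spaces of \cite{Pache}, and the count
of Section~\ref{sectCount} applies to them as well. The only new difficulty is that
a minimal vector $x$ controls the product of the numbers $A_\sigma(\sigma x)$, but
not each of them. We therefore normalize the vectors separately at each embedding,
and recombine the estimates by H\"older's inequality.

\begin{Theorem}\label{thmHumbert}
  (Compare with Corollary~\ref{corCoxeter}.)
  Let $A$ be an extreme Humbert form of rank $n$ over a number field $K$ of
  degree~$d$. Then
  \begin{equation*}
    \gamma(A)^{1/d}\ge
    \begin{cases}
      2\,(n+1)^{-1/n} & \text{if $K$ has a real embedding,}\\[2pt]
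      (2+1/n)\,(2n+1)^{-1/n} & \text{if $K$ is totally complex.}
    \end{cases}
  \end{equation*}
\end{Theorem}

\begin{proof}
  Choose an embedding $\tau$, real if possible, and let $\FF$ be as in
  Proposition~\ref{propVoronoi}. By that proposition, there is a family
  $X=(x_i)_{i\in I}$ of $D(n)$ minimal vectors such that $\tau X$ is perfect.
  Let $\mathcal{B}$ be the set of $n$-element subsets $J$ of $I$ with
  $\det X_J\ne0$. These are the index sets of the bases in $\tau X$, so
  $|\mathcal{B}|\ge(bn+1)^{n-1}$ by Theorem~\ref{thmCount}.

  For an embedding $\sigma$ and for $J\in\mathcal{B}$, put
  \begin{equation*}
    a_{\sigma,J}=\frac{\det A_\sigma\cdot|\sigma(\det X_J)|^2}
                      {\prod_{i\in J}A_\sigma(\sigma x_i)}.
  \end{equation*}
  Lemma~\ref{lemBinet}, applied to the unit vectors
  $A_\sigma^{1/2}\sigma x_i\big/\sqrt{A_\sigma(\sigma x_i)}$ of $\CC^n$, gives
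  \begin{equation*}
    \sum_{J\in\mathcal{B}}a_{\sigma,J}\le\bigl(D(n)/n\bigr)^n.
  \end{equation*}
  For $J\in\mathcal{B}$, the number $\det X_J$ is a nonzero algebraic integer, so
  its norm has absolute value at least~$1$. As the $x_i$ are minimal vectors, we get
  \begin{equation*}
    \prod_\sigma a_{\sigma,J}\ge\frac{\det A}{\mu(A)^n}=\gamma(A)^{-n}.
  \end{equation*}
  H\"older's inequality now yields
  \begin{equation*}
    |\mathcal{B}|\,\gamma(A)^{-n/d}
    \le\sum_{J\in\mathcal{B}}\prod_\sigma a_{\sigma,J}^{1/d}
    \le\prod_\sigma\Bigl(\sum_{J\in\mathcal{B}}a_{\sigma,J}\Bigr)^{1/d}
    \le\bigl(D(n)/n\bigr)^n.
  \end{equation*}
  Thus $\gamma(A)^{1/d}\ge(bn+1)^{1-1/n}\,n/D(n)$. It remains to substitute
  $D(n)=n(n+1)/2$ for $b=1$, and $D(n)=n^2$ for $b=2$.
\end{proof}

Both bounds tend to $2$ as $n$ grows. Together with Example~\ref{exComplex} of
Paragraph~\ref{parExamples}, the theorem gives:

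\begin{Corollary}
  Let $K$ be $\QQ(\sqrt{-1})$ or $\QQ(\sqrt{-3})$. The infimum of $\gamma$ over the
  extreme Humbert forms of rank $n$ over $K$ tends to $4$ as $n\to\infty$.
\end{Corollary}

For $K\ne\QQ$, we do not claim that Theorem~\ref{thmHumbert} is sharp in a fixed
rank, and we have not identified the extreme forms on which $\gamma$ is least.

\end{document}
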